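\documentclass[11pt]{amsart}
\usepackage{amsthm,amsfonts,amssymb}
\usepackage{tikz-cd}
\usepackage{geometry}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheoremstyle{athm}{}{}{\itshape}{}{\scshape}{}{.5em}{\thmnote{#3}}
\theoremstyle{athm}
\newtheorem*{athm}{}
\numberwithin{equation}{section}

\newcommand{\z}{\mathbb{Z}}
\newcommand{\q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\Sb}{\mathbb{S}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\PP}{\mathcal{P}}
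\newcommand{\VV}{\mathcal{V}}
\newcommand{\Es}{\mathsf{E}}
\newcommand{\Bs}{\mathsf{B}}
\newcommand{\Ts}{\mathsf{T}}
\newcommand{\Al}{\mathfrak{A}}
\newcommand{\SL}{{\rm SL}}
\newcommand{\GL}{{\rm GL}}
\newcommand{\PSL}{{\rm PSL}}
\newcommand{\Hk}{{\rm Hk}}
\newcommand{\Fl}{{\rm Fl}}
\newcommand{\Bun}{{\rm Bun}}
\newcommand{\Map}{{\rm Map}}
\newcommand{\bs}{\backslash}
\newcommand{\arr}{\rightarrow}
\newcommand{\se}{\subseteq}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator*{\hocolim}{hocolim}

\begin{document}
\title{The homology of Chevalley groups over global function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A$ be the ring of $S$-integers of a global function field $F$ of characteristic $p$, and let $G$ be a simply connected Chevalley group of rank $d$. We show that, away from $p$ and in degrees below $d|S|$, the homology of $G(A)$ is that of a space built from the \'etale homotopy type of $A$ and from finite reductive groups. This describes the homology of $G(F)$, away from $p$, in every degree. We deduce a formula for the third homology of $\PSL_2(A)$, homology stability for $\SL_n$ in twice the usual range, and a congruence subgroup property in higher degrees. The main tool is a Lefschetz theorem for the non-proper stacks of shtukas.
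\end{abstract}
\maketitle

The Bloch-Wigner exact sequence and its refinements express the third homology of $\SL_2$ and $\PSL_2$ through scissors congruence groups \cite{DS}, \cite{Sus}, \cite{Hut13}, \cite{MT}. Over an arithmetic base one would like to know the groups themselves. For the rational numbers Hutchinson \cite{HutQ} proved that
\[
H_3(\SL_2(\q),\z[\tfrac12])\simeq \Big(K_3^{\rm ind}(\q)\oplus\bigoplus_p\z/(p+1)\Big)\otimes\z[\tfrac12].
\]
So the unstable homology consists of a $K$-theoretic part and one correction term for each prime.

Two questions arise. Does the same hold for rings of $S$-integers? Mirzaii and Torres P\'erez \cite{MT} obtain Bloch-Wigner sequences for some of these rings, under hypotheses that allow only a few units. And what happens in higher degrees, where the Bloch-Wigner sequence is not available? We answer both questions for global function fields, away from the characteristic, and for all simply connected Chevalley groups.

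Let $F$ be a global function field of characteristic $p$ with constant field $\F_q$. Let $S$ be a non-empty finite set of places and $A$ the ring of $S$-integers. Let $G$ be a split, almost simple, simply connected group of rank $d$, and let $\ell\neq p$ be a prime. The answer involves two kinds of spaces, defined precisely in Section~\ref{sec1}.

The first is the \'etale model $\Es(R)$ of $BG(R)$, introduced by Dwyer and Friedlander \cite{DF}, for $R=A$ and for the completions $R=F_v$. Its homotopy groups are computed by \'etale cohomology. For $G=\SL_2$ the spectral sequence is
\begin{equation}\label{descent}
H^i_{\text{\'et}}\big(R,\pi_{j-1}(S^3)\otimes\z_\ell(2)\big)\Longrightarrow\pi_{j-i}\Es(R).
\end{equation}
The second is a space $\Bs_v$ whose mod $\ell$ cohomology is the continuous cohomology of $G(F_v)$. It is glued from the $\ell$-completed classifying spaces of the finite reductive groups attached to the faces of an alcove. For $G=\SL_2$ it is the homotopy pushout of the completions of $B\SL_2(k_v)\leftarrow Bk_v^\times\arr B\SL_2(k_v)$, where $k_v$ is the residue field at $v$. These spaces form a square
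\[
\begin{tikzcd}
BG(A)\ar[r]\ar[d]&\Es(A)\ar[d]\\
\prod_{v\in S}\Bs_v\ar[r]&\prod_{v\in S}\Es(F_v).
\end{tikzcd}
\]
Let $\Ts_S$ be the homotopy pullback of the lower and the right hand maps. Our main result is the following (see Theorem~\ref{main}).

\begin{athm}[{\bf Theorem A.}]
The map $H_n(G(A),\z_{(\ell)})\arr H_n(\Ts_S,\z_{(\ell)})$ is bijective for $n<d|S|$ and surjective for $n=d|S|$. Consequently, for every $n$,
\[
H_n(G(F),\z_{(\ell)})\simeq\varinjlim_S H_n(\Ts_S,\z_{(\ell)}).
\]
\end{athm}

For $\PSL_2$ we obtain explicit formulas (see Theorem~\ref{PSL}). Put $q_v=|k_v|$.

\begin{athm}[{\bf Theorem B.}]
{\rm (i)} If $|S|\geq4$, then
\[
H_3(\PSL_2(A),\z[\tfrac1{2p}])\simeq\Big(\z/(q^2-1)\oplus\bigoplus_{v\in S}\z/(q_v+1)\Big)\otimes\z[\tfrac12].
\]
{\rm (ii)} Let $0<n<|S|$ and $\ell\nmid 2p\prod_{v\in S}(q_v^2-1)$. If $n\leq2\ell-2$, then $H_n(\PSL_2(A),\z_{(\ell)})$ is isomorphic to the group $H_n(K(K_2(A),2),\z_{(\ell)})$ of the Eilenberg-MacLane space. If $\ell$ does not divide the order of $K_2(A)$, it vanishes, with no further condition on $n$.
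\end{athm}

For an arbitrary infinite field, $H_i(\SL_n)$ is stable for $i<n$ \cite{Sch}. Here the range doubles (see Theorem~\ref{stab}).

\begin{athm}[{\bf Theorem C.}]
Let $R=F$, or $R=A$ with $|S|\geq3$. For $n\geq2$ the map
\[
H_i(\SL_n(R),\z[\tfrac1p])\arr H_i(\SL_{n+1}(R),\z[\tfrac1p])
\]
is bijective for $i\leq2n-2$ and surjective for $i=2n-1$.
\end{athm}

The method also applies to congruence subgroups (see Theorem~\ref{csp}).

\begin{athm}[{\bf Theorem D.}]
Let $\mathfrak n$ be a non-zero ideal of $A$ and let $\Gamma(\mathfrak n)$ be the kernel of $G(A)\arr G(A/\mathfrak n)$. Then $G(A/\mathfrak n)$ acts trivially on $H_n(\Gamma(\mathfrak n),\z[\frac1p])$ for $n<d|S|$.
\end{athm}

For $n=1$ this follows from the congruence subgroup property. For $\SL_m$ with $m$ large compared with $n$, results of this type are due to Charney \cite{Cha}.

The rational homology of $G(A)$ was computed by Harder \cite{Har}. It vanishes for $0<n<d|S|$ and is given by cusp forms for $n=d|S|$. So the range in Theorem A cannot be enlarged in general. The torsion was known for special rings such as $\F_q[t]$ and $\F_q[t,t^{-1}]$ (see \cite{Knu}), in the stable range through $K$-theory, and in some cases in degrees at most $3$. Wendt \cite{Wen} studied $\SL_2$ of affine curves over algebraically closed fields in the complementary range $n>|S|$. We do not know of an earlier description of the torsion in all degrees for $\SL_2$ of a global field. Our method gives nothing about $p$-torsion or about number fields.

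The model for Theorem A is the computation of the cohomology of $G(\F_q)$ by Quillen and Friedlander \cite{Qui}, \cite{Fri}, which rests on Lang's theorem. The group $G(A)$ is the group of Frobenius fixed points of an infinite-dimensional group $\GG$, for which Lang's theorem is false. We measure the failure by stacks of shtukas and prove that they contribute only in high degrees. These stacks are not proper, and this is the main difficulty. We overcome it by using that every element of $\GG$ is Frobenius-conjugate to its preimage under Frobenius. Over a valued field, every shtuka is therefore arbitrarily close to having good reduction.

Several ideas come from elsewhere. Lemmas \ref{reduce} and \ref{hasse} adapt arguments of Deligne and Lusztig \cite[\S1, \S9]{DL}. Caraiani and Scholze \cite{CS} used the affineness of Igusa varieties to prove vanishing theorems with torsion coefficients. The decomposition by parahoric subgroups in Proposition~\ref{cube} is in the spirit of Tao and Travkin \cite{TT}. The proof of Proposition~\ref{model} follows Gaitsgory \cite{Gai} and Gaitsgory and Lurie \cite{GL}.

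Section~\ref{sec1} introduces the stacks and spaces that we use. Section~\ref{sec2} proves the Lefschetz theorem for shtukas. Theorems A and D are proved in Section~\ref{sec3}, and Theorems B and C in Section~\ref{sec4}.

\medskip
\noindent{\bf Notations.}
Let $C$ be the smooth projective curve with function field $F$, and put $U=C\setminus S=\Spec A$. We write $r=|S|$, $k=\overline{\F}_q$ and $\bar S=S(k)$. Schemes and stacks are considered over $k$ unless another base is named. If $X$ is defined over $\F_q$, then $\sigma$ is its Frobenius endomorphism, and $X^\sigma$ is the stack of points $x$ with an isomorphism $\sigma(x)\simeq x$. Coefficients are $\Lambda=\z/\ell$ when not shown. A complex is {\it $n$-connective} if its homology vanishes in degrees below $n$. The {\it total cofibre} of a cube of complexes $(K_J)_{J\se E}$ is the cone of $\hocolim_{J\neq E}K_J\arr K_E$.

\section{The stacks of parahoric bundles}\label{sec1}

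For a stack $X$ and a closed substack $D$, let $C^*(X,D)$ be the complex of relative \'etale cochains. Our stacks are obtained, by increasing unions and simplicial resolutions, from schemes of finite type and from pro-unipotent torsors over them. Such torsors do not change the cohomology. Hence $C^*(X,D)$ is dual to a complex $C_*(X,D)$, which commutes with these colimits and satisfies the K\"unneth formula.

\begin{lem}\label{formal}
Let $\HH$ be a connected group ind-scheme.
\par{\rm (i)} If $\HH$ acts on a pair $(X,D)$, then the lowest non-zero cohomology groups of $(\HH\bs X,\HH\bs D)$ and of $(X,D)$ lie in the same degree, and pull-back identifies them.
\par{\rm (ii)} Let $\HH$ act on $X_1$ and $X_2$, and assume that all three have finite cohomology groups. Then
\[
C^*(\HH\bs X_1)\otimes^L_{C^*(B\HH)}C^*(\HH\bs X_2)\simeq C^*(\HH\bs(X_1\times X_2)).
\]
\end{lem}
\begin{proof}
(i) The chains of the quotient are the realization of $C_*(\HH)^{\otimes\bullet}\otimes C_*(X,D)$, and $H_0(\HH)=\Lambda$.

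(ii) Let $K$ be the direct image of $\Lambda$ under $\HH\bs X_1\arr B\HH$. Its cohomology sheaves are constant of finite rank. The comparison map makes sense for every such complex $K$, and it is a quasi-isomorphism for $K=\Lambda$. Since $H^1(B\HH)=0$, both sides lie in degrees $\geq n$ if $K$ does. Now truncate $K$.
\end{proof}

Let $|X|$ denote the $\ell$-adic \'etale homotopy type of $X$ \cite{Fri}. Suppose that $X$ is connected, that $H^1(X)=0$ and that its cohomology groups are finite. Then $|X|$ is a simply connected $\ell$-complete space with the same cochains as $X$. Let $|X|^{h\sigma}$ be the space of paths from a point $x$ to $\sigma(x)$. By the Eilenberg-Moore theorem its cochains are $C^*(X)\otimes^L_{C^*(X\times X)}C^*(X)$. This gives a natural map
\begin{equation}\label{lang}
C_*(X^\sigma)\arr C_*(|X|^{h\sigma}).
\end{equation}
By Lemma~\ref{formal}(ii), applied to $\HH\times\HH$, it is a quasi-isomorphism if $X=B\HH$ with $\HH$ connected.

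Let $LG$ be the loop group of $G$ and $\Delta$ the set of the $d+1$ simple reflections of its affine Weyl group. For $J\subsetneq\Delta$ let $P_J\se LG$ be the standard parahoric subgroup. Put $P_\Delta=LG$, $I=P_\emptyset$ and $\Fl_J=LG/P_J$.

Put $\Sb=S\times\Delta$. A subset $J=(J_v)_{v\in S}$ of $\Sb$ is called {\it spherical} if $J_v\neq\Delta$ for all $v$. For any $J\se\Sb$ let
\[
\FF_J=\prod_{x\in\bar S}\Fl_{J_x},
\]
where $J_x=J_v$ if $x$ lies over $v$. The group ind-scheme $\GG:R\mapsto G(A\otimes_{\F_q}R)$ acts on $\FF_J$ by Laurent expansion. For a finite subscheme $N\subset U$ defined over $\F_q$, let $G_N(R)=G(\OO_N\otimes_{\F_q}R)$, and let $\Gamma(N)$ be the kernel of $G(A)\arr G(\OO_N)$. This map is surjective, because $G(\OO_N)$ is generated by root elements. We put
\[
Y_{J,N}=\GG\bs(\FF_J\times G_N),\qquad Y_J=\GG\bs\FF_J.
\]

By a theorem of Drinfeld and Simpson \cite{DrS}, a family of $G$-bundles on $C$ is, \'etale locally on the base, trivial outside any given point. So for spherical $J$, the stack $Y_{J,N}$ is the smooth algebraic stack of bundles with parahoric structure at $S$ and level structure at $N$ \cite{Hei}.

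\begin{lem}\label{strata}
{\rm (i)} If $J$ is spherical, then $Y_{J,N}^\sigma$ is the discrete groupoid $\Gamma(N)\bs\FF_J(\F_q)$. The homotopy colimit of these groupoids is $B\Gamma(N)$.
\par{\rm (ii)} If $J$ is not spherical, then $\GG$ acts transitively on $\FF_J\times G_N$, and the stabilizer $\GG_J$ of the base point of $\FF_J$ is connected. In particular, $\GG$ is connected.
\end{lem}
\begin{proof}
(i) The fixed point stack is the discrete groupoid of $\F_q$-points, as in \cite[Proposition 2.16]{Var}. By Harder's theorem $H^1(F,G)=1$ and strong approximation, all $G$-bundles on $\Spec A$ are trivial. This identifies the groupoid. The homotopy colimit of the sets $\FF_J(\F_q)$ is the product of the Bruhat-Tits buildings of the groups $G(F_v)$, which is contractible.

(ii) Choose $x$ with $J_x=\Delta$. By the theorem of Drinfeld and Simpson, $\GG$ is \'etale locally transitive on the product of the affine Grassmannians at the other points of $\bar S$. The remaining data are flags and level structures. Locally these can be moved by root elements, and root elements lift to $C\setminus\{x\}$.

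For connectedness we use an argument of Drinfeld \cite[\S5]{LS}. An element $h\in\GG_J(k)$ is a product of root elements of $G(k(C))$. So it is joined to $1$ by an affine line in the group $\GG'$ attached to a smaller open set $U'$. The quotient $\GG'/\GG_J$ is a product of affine flag varieties, and Schubert varieties are simply connected. Hence the $\pi_0(\GG_J)$-torsor induced by $\GG'\arr\GG'/\GG_J$ is trivial. So $\GG_J\arr\pi_0(\GG_J)$ extends to a locally constant function on $\GG'$, and $h$ lies in the neutral component.
\end{proof}

\begin{prp}\label{model}
Evaluation induces an equivalence $|B\GG|\simeq\Map(|U|,|BG|)$.
\end{prp}
\begin{proof}
Over $\C$ this follows from Teleman's theorem \cite{Tel} that the algebraic maps from a smooth affine curve to $G$ have the homotopy type of the continuous maps. Lift $(C,\bar S)$ to the ring $O$ of Witt vectors of $k$, and embed $O$ in $\C$. Call an $O$-stack {\it good} if its cohomology maps isomorphically to that of its fibres over $k$ and over $\C$. Colimits of good stacks are good. So are $BG$ and the product of a good stack with $U$. It therefore suffices to show that $B\GG$ is good.

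The map $\Bun_G\arr B\GG$ is a fibration whose fibre is a product of affine Grassmannians, which are paved by affine spaces. By comparison of Leray spectral sequences, it suffices to show that $\Bun_G$ is good. Let $\mathcal R$ classify the $G$-bundles on $C$ with a trivialization outside an unspecified relative divisor. For an affine scheme $\Omega$, let $\Omega^{\rm rat}$ classify the maps to $\Omega$ defined outside such a divisor. Then $\Bun_G=G^{\rm rat}\bs\mathcal R$.

First, $\mathcal R$ is good. It is covered, in the flat topology, by the Beilinson-Drinfeld Grassmannians over the powers of $C$. A term of the \v Cech nerve classifies several tuples of points together with a bundle trivialized outside the intersection of their supports. It is an increasing union of proper $O$-schemes, each stratified by affine space bundles over configuration spaces of $C$. The compactly supported cohomology of these strata is constant over $O$. So these proper schemes are good.

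Second, $G^{\rm rat}$ is acyclic over every base. Cover $G$ by the Weyl translates of the big cell. This gives an open cover of $G^{\rm rat}$ whose intersections have the form $\Omega^{\rm rat}$, with $\Omega$ a fibrewise dense principal open subset of an affine space $\mathbb A^n$. Fix a section $x$ of $C$. Then $\Omega^{\rm rat}$ is the realization of the simplicial functor that classifies relative effective divisors $E_0\leq\dots\leq E_j$ together with an element $f\in\bigcup_cH^0(C,\OO(E_0+cx))^n$ which sends the generic point of every fibre into $\Omega$. For fixed divisors and large $c$, these $f$ form the complement of a closed subset in a vector bundle. Evaluation at many points shows that the fibrewise codimension of this subset tends to infinity with $c$. So forgetting $f$ does not change the cohomology. What remains is the nerve of a directed set, which is contractible.
\end{proof}

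The map $G[t,t^{-1}]\arr LG$ is an isomorphism on cohomology, because both groups fibre over the affine Grassmannian with fibres that contract to $G$. So $|BLG|$ is the free loop space of $|BG|$. Comparison with $\C$ shows that the map $|B\GG|\arr|BLG|$ attached to $x\in\bar S$ is restriction to a loop around $x$. Let $\sigma_v$ be the $q_v$-Frobenius. The spaces in the introduction are
\[
\Es(A)=|B\GG|^{h\sigma},\qquad \Es(F_v)=|BLG|^{h\sigma_v},\qquad
\Bs_v=\hocolim_{J\subsetneq\Delta}|BP_J|^{h\sigma_v}.
\]
By Proposition~\ref{model} the first two are the \'etale models of \cite{DF}. They are simply connected, since $|BG|$ is $3$-connected. By (\ref{lang}) and Lang's theorem, $|BP_J|^{h\sigma_v}$ is the $\ell$-completed classifying space of the finite reductive quotient of $P_J(k_v)$.

By Lemma~\ref{formal}(ii), $|Y_J|$ is the homotopy pullback of $|B\GG|\arr\prod_x|BLG|\leftarrow\prod_x|BP_{J_x}|$. Homotopy fixed points commute with pullbacks, and homotopy colimits of spaces commute with base change. Hence
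\begin{equation}\label{TS}
|Y_J|^{h\sigma}\simeq\Es(A)\times_{\prod_v\Es(F_v)}\prod_v|BP_{J_v}|^{h\sigma_v},
\qquad
\Ts_S\simeq\hocolim_{J\ {\rm spherical}}|Y_J|^{h\sigma}.
\end{equation}
The map $BG(A)\arr\Ts_S$ is induced by the maps $Y_J(\F_q)\arr|Y_J|^{h\sigma}$. For $S\subset S'$, the map $\Ts_S\arr\Ts_{S'}$ is obtained by taking $P_{J_v}=G[[t]]$ at the new places.

By Weil's theorem, $1$ is not an eigenvalue of Frobenius on the rational homotopy groups of any of the spaces above. So all these fixed point spaces have finite homotopy groups, and their reduced integral homology groups are finite $\ell$-groups.

\section{The cohomology of the stacks of shtukas}\label{sec2}

Write $\FF=\FF_\emptyset$ and $Y=Y_\emptyset$. Let $W$ be the product of the affine Weyl groups at the points of $\bar S$. Frobenius permutes its simple reflections by an automorphism $\delta$. Each simple reflection $s$ defines a $\Pb^1$-fibration $\FF\arr\FF_s$.

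Let $\underline s=(s_1,\dots,s_m)$ be a word. A {\it gallery} is a sequence $y=(y_0,\dots,y_m)$ of points of $\FF$ such that $y_{i-1}$ and $y_i$ have the same image in $\FF_{s_i}$. Let $\Hk$ be the quotient of the space of galleries by $\GG$. Put
\[
\widetilde Z_N=\{(b,y,\psi):\ b\in\GG,\ y\text{ a gallery},\ \psi\in G_N,\ \ y_m=b\sigma(y_0),\ \ \psi=b\sigma(\psi)\}.
\]
The group $\GG$ acts by $g(b,y,\psi)=(gb\sigma(g)^{-1},gy,g\psi)$, and $Z_N=\GG\bs\widetilde Z_N$ is a stack of shtukas with fixed legs. Let $D_i$ be the locus $y_{i-1}=y_i$ and let $D=\bigcup_iD_i$. We use the same letters for their preimages.

We need the following standard facts; see \cite[Proposition 2.16, Theorem 2.20]{Var}, whose proofs apply to Iwahori level. Since $d\sigma=0$, the stack $Z_N$ is a smooth Deligne-Mumford stack of dimension $m$, locally of finite type, and $D$ is a divisor with normal crossings. The map $Z_N\arr Z_\emptyset$ is a Galois covering with group $G(\OO_N)$. A quasi-compact open substack becomes a scheme at sufficiently deep level.

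\begin{thm}\label{lef}
For every word of length $m$ and every $N$, we have $H^i(Z_N,D)=0$ for $i<m$.
\end{thm}

We will show that $D$ supports a section $\xi$ of an ample line bundle. A general hyperplane section close to $\{\xi=0\}$ detects the cohomology below degree $m$. On the other hand, such a hyperplane section can be deformed into $D$.

We begin with a remark. For $\underline w=(w_0,\dots,w_n)$ in $W^{n+1}$, define $\widetilde Z_{\underline w}$ like $\widetilde Z_N$, but using sequences $(y_0,\dots,y_{n+1})$ whose successive relative positions are $\leq w_0,\dots,\leq w_n$. Let $\partial$ be the locus where one of the inequalities is strict. Let $\underline s$ be a concatenation of reduced words for the $w_i$. The Demazure map $\widetilde Z_N\arr\widetilde Z_{\underline w}$ is proper, the preimage of $\partial$ is $D$, and the map is an isomorphism outside $D$. Hence
\begin{equation}\label{demazure}
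C^*(\widetilde Z_{\underline w},\partial)\simeq C^*(\widetilde Z_N,D),
\end{equation}
and the same holds for the quotients by $\GG$.

\begin{lem}\label{reduce}
It suffices to prove Theorem~$\ref{lef}$ when $\underline s$ is a reduced word for an element $w\neq1$ such that $w\delta$ has minimal length in its $W$-conjugacy class.
\end{lem}
\begin{proof}
Write $K(\underline s)=C^*(Z_N,D)$ and use induction on $m$. By (\ref{demazure}), braid moves do not change $K(\underline s)$.

Neither does the cyclic shift $(s_1,\dots,s_m)\mapsto(s_2,\dots,s_m,\delta(s_1))$. Indeed, it is realized by the map $y\mapsto(y_1,\dots,y_m,b\sigma(y_1))$. Any $m$ successive shifts compose to the Frobenius map of the stack, which is an isomorphism on cohomology.

Suppose that $s_i=s_{i+1}$. Let $\underline s'$ and $\underline s''$ be obtained by deleting one and both of these letters. Forgetting $y_i$ gives a $\Pb^1$-bundle over the stack of $\underline s'$, with the two sections $D_i$ and $D_{i+1}$. They meet exactly over the stack of $\underline s''$. The complement of the sections has fibres $\mathbb G_m$ and $\mathbb A^1$. So $K(\underline s)$ is an iterated extension of
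\[
K(\underline s')[-1],\qquad K(\underline s')[-2],\qquad K(\underline s'')[-2],
\]
and the claim follows by induction. This covers all non-reduced words, because braid moves produce a repeated letter in such a word.

By a theorem of He and Nie \cite[\S2]{HN}, every element of $W\delta$ can be taken to an element of minimal length in its class by a sequence of conjugations by simple reflections, none of which increases the length. Each non-trivial such conjugation is a cyclic shift, or the inverse of one, of a suitable reduced word.
\end{proof}

From now on $\underline s$ is as in Lemma~\ref{reduce}. Fix a closed embedding $G\subset\SL(V)$ over $\F_q$, with weight spaces $V_\chi$ for the maximal torus $T$. Let $\mathfrak a=(X_*(T)\otimes\mathbb R)^{\bar S}$ and let $\Al\subset\mathfrak a$ be the open fundamental alcove.

Let $M=(M_x)_{x\in\bar S}$ be a family of $I$-stable lattices in $V((t))$. For $y\in\FF$, gluing $V\otimes\OO_U$ to the lattices $y_xM_x$ gives a vector bundle $\VV_M(y)$ on $C$. Let $\DD_M$ be the line bundle $\det R\Gamma(C,\VV_M)^{-1}$ on $Y$.

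For a rational point $\lambda\in\overline\Al$ with denominator $\nu$, let $\mathsf M(\lambda)$ be the list of the families
\[
M_x=\bigoplus_\chi t^{\lceil a-\chi(\lambda_x)\rceil}V_\chi[[t]],\qquad a=0,\tfrac1\nu,\dots,\tfrac{\nu-1}\nu .
\]
They are stable under the parahoric subgroup fixing $\lambda$.

\begin{lem}\label{hasse}
There are positive integers $n_1,\dots,n_m$, rational points $\lambda_0,\dots,\lambda_{m-1}\in\Al$ and an isomorphism
\[
\OO\Big(\sum n_iD_i\Big)\simeq\MM\otimes\PP(y_m)\otimes\PP(\sigma y_0)^{-1}
\]
on $\Hk$. Here $\PP$ is a product of integral powers of bundles $\DD_M$, and $\MM$ is a product of positive powers of all the bundles $\DD_M(y_i)$ with $0\leq i<m$ and $M\in\mathsf M(\lambda_i)$.
\end{lem}
\begin{proof}
We compute additively in Picard groups tensored with $\q$. A character $\chi$ of $T^{\bar S}$ defines a line bundle $\OO(\chi)$ on $Y$. Let $\kappa:\mathfrak a\arr\mathfrak a^*$ be the positive definite invariant form given on each factor by $\lambda\mapsto\sum_\chi\dim(V_\chi)\chi(\lambda)\chi$. The mean of $\lceil a-\chi(\lambda_x)\rceil$ over $a$ is $-\chi(\lambda_x)+\frac{\nu-1}\nu$, and the weights of $V$ sum to zero. So the mean of the bundles $\DD_M$, $M\in\mathsf M(\lambda)$, is
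\[
\LL_\lambda=\DD_{V[[t]]}-\OO(\kappa(\lambda)).
\]
Regard $\mathfrak a$ as the hyperplane $\mathfrak a\times\{1\}$ in $\hat{\mathfrak a}=\mathfrak a\oplus\mathbb R$. Then $W$ and $\delta$ act linearly, affine roots are linear forms, and $\LL_\mu$ extends linearly to all rational $\mu\in\hat{\mathfrak a}$. Frobenius pull-back gives $\LL_{\delta\mu}(\sigma y)=q\LL_\mu(y)$.

Let $a_s$ be the simple affine root of $s$, with linear part $\alpha$. If $a_s(\mu)=0$, then $\LL_\mu$ comes from $\GG\bs\FF_s$, since this is true on the corresponding face of $\overline\Al$. We have $\kappa(\alpha^\vee)=\kappa_s\alpha$ with $\kappa_s>0$. Hence $\LL_{\alpha^\vee}$ is $\kappa_s$ times the relative tangent bundle $\OO(-\alpha)$ of $\FF\arr\FF_s$. On the square of a $\Pb^1$-bundle, the sum of the two relative tangent bundles is twice the diagonal. Therefore
\[
\LL_\mu(y_i)-\LL_{s_i\mu}(y_{i-1})=\kappa_{s_i}a_{s_i}(\mu)D_i.
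\]
Put $u_i=s_1\cdots s_i$, $\Al_i=u_i\Al$ and $L_i(\mu)=\LL_{u_i^{-1}\mu}(y_i)$. Extend the sequence of alcoves to all $i\in\z$ by $\Al_{i+m}=w\delta\Al_i$. Let $\beta_i$ be the affine root that is negative on $\Al_{i-1}$ and positive on $\Al_i$. The last formula reads
\begin{equation}\label{step}
L_i(\mu)-L_{i-1}(\mu)=\kappa_{s_i}\beta_i(\mu)D_i .
\end{equation}

Choose rational points $\lambda_i\in\Al$, and put $\eta_i=u_i\lambda_i$ for $0\leq i<m$. Define, for all $i\in\z$,
\[
\eta_{i+m}=q^{-1}w\delta\,\eta_i,\qquad \mu_i=\sum_{j\geq i}\eta_j .
\]
The series converges to a rational vector, and $\mu_{i+m}=q^{-1}w\delta\mu_i$. For a general choice of the $\lambda_i$, no $\mu_i$ lies on a wall. Summing (\ref{step}) gives
\[
\sum_{i=1}^m\kappa_{s_i}\beta_i(\mu_i)D_i=\sum_{i=0}^{m-1}\LL_{\lambda_i}(y_i)+\LL_{\delta\mu_0/q}(y_m)-\LL_{\delta\mu_0/q}(\sigma y_0).
\]
It remains to show that $\beta_j(\mu_j)>0$ for all $j$.

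Let $\mathcal E$ be the set of pairs $(\beta,i)$, where $\beta$ is an affine root with $\beta(\mu_i)<0<\beta(\mu_{i+1})$. Modulo the period $m$, it has at least as many elements as there are walls between $\mu_0$ and $w\delta\mu_0$. This number is the length of a conjugate of $w\delta$, so it is at least $m$.

Let $(\beta,i)\in\mathcal E$. Then $\beta(\eta_i)<0$. Since $\beta(\mu_{i+1})>0$, there is a first $j>i$ with $\beta(\eta_j)>0$. It follows that $\beta=\beta_j$ and
\[
\beta(\mu_i)<0<\beta(\mu_{i+1})\leq\dots\leq\beta(\mu_j).
\]
Thus $\beta_j(\mu_j)>0$, and $j$ determines $(\beta,i)$. The map $(\beta,i)\mapsto j$ is injective and compatible with the period. By the count above it is onto $\z$.
\end{proof}

On $Z_N$, the element $b$ identifies $\PP(\sigma y_0)$ with $\PP(y_m)$. So the canonical section of $\OO(\sum n_iD_i)$ becomes a section $\xi$ of $\MM$.

We now construct more sections. Let $N\neq\emptyset$ and let $a,n$ be large. Since $G_{aN}$ has no characters, twisting by $aN$ does not change $\DD_M$. Restriction of sections to $nN$ induces a morphism
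\[
\DD_M^{-1}\arr\textstyle\bigwedge^{h}H^0\big(\VV_M(aN)|_{nN}\big)
\]
on all of $Y$, where $h$ is the Euler characteristic of $\VV_M(aN)$. A level structure at $nN$ trivializes the target, and the coordinates are then sections of $\DD_M$. Their products are sections of $\MM$ on $Z_{nN}$, which we denote by $\theta_j$.

\begin{lem}\label{plucker}
Let $Z^\circ\subset Z_\emptyset$ be a quasi-compact open substack, with preimage $Z^\circ_{nN}$. For $a$ large, and then $n$ large, the $\theta_j$ define an injective morphism from $Z^\circ_{nN}$ to a projective space.
\end{lem}
\begin{proof}
On $Z^\circ$ the bundles $\VV_M(y_i)$ form a bounded family. For $a$ large, $\VV_M(y_i)(aN)$ is generated by its sections and has no $H^1$. For $n$ large, a section of a bundle in a given bounded family is zero if it vanishes on $nN$. We use this principle several times. First, it shows that the $\theta_j$ are products of the Pl\"ucker coordinates of the spaces of global sections, regarded as subspaces of the spaces of sections over $nN$.

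Suppose that $(b,y,\psi)$ and $(b',y',\psi')$ give the same subspaces. Then $\VV_M(y_i)(aN)$ and $\VV_M(y'_i)(aN)$ are quotients of one trivial bundle. The kernel of each quotient map is sent to the other quotient by a map that vanishes on $nN$. So there are isomorphisms $\VV_M(y_i)\simeq\VV_M(y_i')$ which equal $\psi'\psi^{-1}$ on $nN$.

By the same principle they all have the same restriction $f$ to $U$, the matrix $f$ fixes a tensor whose stabilizer in $\GL(V)$ is $G$, and $fb=b'\sigma(f)$. In particular $f\in\GG(k)$. The stabilizer of the lattices in $\mathsf M(\lambda_i)$ contains $I(k)^{\bar S}$ and no simple reflection, so it equals $I(k)^{\bar S}$. Hence $fy=y'$.
\end{proof}

The next proposition takes the place of properness. We write $N$ for $nN$, and put $K=k((\tau))$.

\begin{prp}\label{tube}
Let $c_j\in\tau k[[\tau]]$. Let $X$ be a closed subscheme of $\widetilde Z_N\otimes K$, of finite type over $K$, on which $\xi=\sum c_j\theta_j$. Then the map $H^*(Z_N,D)\arr H^*(X,D)$ is zero.
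\end{prp}
\begin{proof}
We use the \'etale cohomology of rigid spaces \cite{Hub}. For $\ell\neq p$ it agrees with algebraic cohomology, it is computed by nearby cycles on a formal model, and it is not changed by finite radicial covers or by bundles of closed polydiscs.

{\it Step 1: we make $b$ almost integral.}
Expand the matrices $b^{\pm1}$ and $\psi^{\pm1}$ in $\F_q$-bases of $A$ and $\OO_N$. For a positive integer $c$, let $X_c\subset X^{\rm an}$ be the quasi-compact open subset where all coefficients have absolute value at most $|\tau|^{-c}$. The groups $H^*(X_c,D)$ are finite, by the constructibility of nearby cycles. So $H^*(X,D)$ is their inverse limit, and we may fix $c$.

Let $e$ be a large integer and put $\epsilon=cq^{-e}$. The implied constants below do not depend on $e$. Extract $q^e$-th roots of all functions on $X_c$. We have
\[
\sigma^{-1}(b)\cdot(b,y,\psi)=(\sigma^{-1}(b),\ \sigma^{-1}(b)y,\ \sigma^{-1}(\psi)).
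\]
Apply this operation $e$ times, and call the result $(b,y,\psi)$ again. The map to $Z_N$ has not changed. Now $\tau^\epsilon b^{\pm1}$ and $\tau^\epsilon\psi^{\pm1}$ are integral. The $y_i$ lie in a projective subvariety of $\FF$ on which the lattices have poles and zeros of order $O(e)$.

By projectivity the $y_i$ extend to a formal model of $X_c$ that is projective over an affine formal scheme. After passing to an affine space bundle (Jouanolou's trick), we may assume that the model is $\Spf R$, with $R$ reduced and $\tau$-torsion free. So $y$ is a gallery over $R$, while the equation $y_m=b\sigma(y_0)$ holds over $R[1/\tau]$. For every $M$, the quotient of $V\otimes R((t))$ by a lattice is $\tau$-torsion free. Hence
\begin{equation}\label{lattice}
\tau^\epsilon b\,\sigma(y_0)M\se y_mM,\qquad \tau^\epsilon b^{-1}y_mM\se\sigma(y_0)M.
\end{equation}

{\it Step 2: every point is close to $D$.}
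Take a point of $R$ with values in the ring of integers $O'$ of a finite extension of $K$. It defines an $O'$-point of $\Hk$, and hence norms on the fibres of all our line bundles. Let $\rho_i$ be the absolute value of a local equation of $D_i$.

Each $\theta_j$ is a polynomial of fixed degree in the coefficients of $\psi^{-1}$, with integral sections as coefficients. So $|\theta_j|\leq|\tau|^{-O(\epsilon)}$, and therefore $|\xi|\leq|\tau|^{1-O(\epsilon)}$.

Next we estimate the effect of $b$ on $\DD_M$. Choose $a'=O(e)$ such that $\VV_M(y_m)(a'N)$ and $\VV_M(\sigma y_0)(a'N)$ have no $H^1$. Their modules of sections are free $O'$-modules of rank $O(e)$. By (\ref{lattice}), the maps $\tau^\epsilon b^{\pm1}$ between them are integral. So $b$ changes the norm on $\DD_M$, and hence on $\PP$, by a factor of at most $|\tau|^{-O(e\epsilon)}$.

Since $e\epsilon$ tends to $0$, Lemma~\ref{hasse} gives, for large $e$,
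\[
\prod_i\rho_i^{n_i}\leq|\tau|^{1-O(e\epsilon)}\leq|\tau|^{1/2}.
\]
Fix $e_0$ with $q^{e_0}\geq2\sum n_i$ and put $\varpi=\tau^{1/q^{e_0}}$. Then at every point we have $\rho_i\leq|\varpi|$ for some $i$. We also take $e\geq e_0$ so large that $|\tau|^{-2\epsilon}|\varpi|^{q-1}<1$.

{\it Step 3: we deform the gallery.}
The galleries starting at $y_0$ form a smooth projective $R$-scheme with the section $y$. Let $\NN=\Sp R'[1/\tau]$ be the closed tube of radius $|\varpi|$ around this section. Over $R'$ we have a gallery $y'$ with $y'_0=y_0$ and $y'\equiv y$ modulo $\varpi$. We claim that the map $\Spec R[1/\tau]\arr Z_N$ extends to $\Spec R'[1/\tau]$, in such a way that the preimage of $D_i$ is $\{y'_{i-1}=y'_i\}$.

Let $\mathcal K$ be the group of those elements of $\varprojlim_jLG(R'/\varpi^j)^{\bar S}$ that are congruent to $1$ modulo $\varpi$. Since $LG^{\bar S}\arr\FF$ is formally smooth, there is $\gamma\in\mathcal K$ with $\gamma y_m=y'_m$. Multiplying on the right by the inverse of its restriction to the section, we may assume that $\gamma=1$ there. For $h,h'\in\mathcal K$ we have, in the Gauss norm,
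\[
\|b\sigma(h)b^{-1}-b\sigma(h')b^{-1}\|\leq|\tau|^{-2\epsilon}\|h-h'\|^q .
\]
So $h\mapsto b\sigma(h)b^{-1}\gamma^{-1}$ is a contraction of $\mathcal K$. Its unique fixed point $h$ is equal to $1$ on the section and satisfies
\begin{equation}\label{hensel}
b\,\sigma(h)=h\gamma\,b .
\end{equation}

By Grothendieck's existence theorem, the galleries $hy'$ over the rings $R'/\varpi^j$ define a point $(\mathcal E_0,\dots,\mathcal E_m)$ of $\Hk(R')$. By (\ref{lattice}) and (\ref{hensel}), modulo every $\varpi^j$ the matrix $\tau^\epsilon b$ maps $\sigma(hy_0)M$ into $hy'_mM$, and $\tau^\epsilon b^{-1}$ maps in the opposite direction. By the existence theorem again, these maps come from morphisms of vector bundles on $C_{R'}$. Their composites are $\tau^{2\epsilon}$.

After inverting $\tau$, we see that $b$ induces isomorphisms of these vector bundles. They are compatible with the inclusions of lattices and with the tensor defining $G$, as one checks on the $\tau$-adic completion of $U_{R'}$. Since $R'$ is reduced, they give an isomorphism $\sigma(\mathcal E_0)\simeq\mathcal E_m$ in $Y(R'[1/\tau])$. Together with $\psi$, this is the required extension.

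{\it Step 4: conclusion.}
By Step 3, the map in the proposition, followed by restriction to $\Sp R[1/\tau]$, factors through $H^*(\NN,D)$. Locally on $\Spf R$, choose \'etale coordinates $z_1,\dots,z_m$ along the section $y$ such that each $D_i$ meeting the section is given by $z_i=0$. Then $\NN$ is the polydisc $|z_i-z_i(y)|\leq|\varpi|$.

By Step 2 the base is covered by the quasi-compact open sets $\{\rho_i\leq|\varpi|\}$. Over the $i$-th one, the pair $(\NN,D)$ is the product of the pair $(\{|z_i|\leq|\varpi|\},\{0\})$ with another pair. A disc is acyclic. So the relative cohomology vanishes locally on the base, and $H^*(\NN,D)=0$.
\end{proof}

\begin{proof}[Proof of Theorem~$\ref{lef}$]
By the Hochschild-Serre spectral sequence we may assume that $N\neq\emptyset$. Suppose that $\alpha\in H^i(Z_N,D)$ is a non-zero class of lowest degree, and that $i<m$. By Lemma~\ref{formal}(i), $\alpha$ is non-zero on $\widetilde Z_N$. So it is non-zero on the preimage $\widetilde Z^\circ_N$ of some quasi-compact open substack $Z^\circ$. The degree of $Z_{nN}\arr Z_N$ is a power of $p$, so $\alpha$ remains non-zero on $\widetilde Z^\circ_{nN}$. Replacing $N$ by $nN$, we may assume that $Z^\circ_N$ is a scheme and, by Lemma~\ref{plucker}, that
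\[
\phi=(\xi:\theta_1:\theta_2:\cdots):Z^\circ_N\arr\Pb
\]
is a quasi-finite map to a projective space.

Let $j$ be the inclusion of the complement of $D$. Then $j_!\Lambda[m]$ is perverse, so $Q=R\phi_*j_!\Lambda[m]$ lies in perverse degrees $\geq0$. By Artin's theorem, $R\Gamma_c(\Pb\setminus H,Q)$ lies in degrees $\geq0$ for every hyperplane $H$ \cite[2.2.5, \S4.1]{BBD}. For general $H$, the formation of $Q$ commutes with restriction to $H$, by Deligne's generic base change theorem \cite[Th. finitude, 1.9]{SGA}. For such $H$ we obtain
\[
H^{i'}(Z^\circ_N,D\cup\phi^{-1}H)=0\qquad\text{for }i'<m.
\]

The hyperplanes $\xi=\sum c_j\theta_j$ with $c_j\in\tau k[[\tau]]$ are Zariski dense. So, working over an algebraic closure of $K$, we may take $H$ of this form. By Lemma~\ref{formal}(i), the same vanishing holds on $\widetilde Z^\circ_N$. Hence $\alpha$ is non-zero on the preimage of $H$ in $\widetilde Z^\circ_N$, and therefore on a subscheme of finite type of this preimage. This contradicts Proposition~\ref{tube}.
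\end{proof}

\section{A local-global description of the homology}\label{sec3}

\begin{prp}\label{cube}
The total cofibre of the cube $\big(C_*(Y^\sigma_{J,N})\big)_{J\se\Sb}$ is $(d+1)r$-connective.
\end{prp}
\begin{proof}
We have $Y^\sigma_{J,N}=\GG\bs X_J$, where
\[
X_J=\{(b,y,\psi)\in\GG\times\FF_J\times G_N:\ y=b\sigma(y),\ \psi=b\sigma(\psi)\}.
\]
Pull the covering $\FF\arr\FF_J$ back to $X_J$ and form its \v Cech nerve. The term $X_J^{[n]}$ consists of the tuples $(b,y_0,\dots,y_n,\psi)$, with $y_i\in\FF$ and $\psi=b\sigma(\psi)$, such that $y_0,\dots,y_n,b\sigma(y_0)$ have the same image in $\FF_J$. Colimits preserve connectivity. So it suffices to treat the cube $(C_*(X^{[n]}_J))_J$ for each $n$.

The $X^{[n]}_J$ are closed in $X^{[n]}_\Sb$, and $X^{[n]}_J\cap X^{[n]}_{J'}=X^{[n]}_{J\cap J'}$. Hence the total cofibre is
\[
C_*\Big(X^{[n]}_\Sb,\bigcup_{J\neq\Sb}X^{[n]}_J\Big).
\]
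Filter it by the successive relative positions $\underline w$ of $y_0,\dots,y_n,b\sigma(y_0)$. The graded pieces are the complexes $C_*(\widetilde Z_{\underline w},\partial)$, for those $\underline w$ whose reduced words together contain a letter above every element of $\Sb$. The total length of such a $\underline w$ is at least $|\Sb|=(d+1)r$. The claim follows from (\ref{demazure}), Theorem~\ref{lef} and Lemma~\ref{formal}(i).
\end{proof}

Let $\Phi_v$ be the homotopy fibre of $\Bs_v\arr\Es(F_v)$. The homotopy fibre of $\Ts_S\arr\Es(A)$ is $\prod_{v\in S}\Phi_v$.

\begin{lem}\label{local}
We have $\widetilde H_i(\Phi_v,\z)=0$ for $i\leq2d$.
\end{lem}
\begin{proof}
These groups are finite $\ell$-groups, so we may work modulo $\ell$. For $J\se\Delta$, the stack $(BP_J)^{\sigma_v}$ is the realization of a simplicial object with terms $P_J^{n+1}$. The total cofibre of the cube $(C_*(P_J^{n+1}))_{J\se\Delta}$ is the complex of chains of an $I^{n+1}$-torsor over the pair
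\[
\Big(\Fl_\emptyset^{n+1},\ \bigcup_{J\neq\Delta}(P_J/I)^{n+1}\Big).
\]
The Schubert cells outside the union have dimension at least $d+1$. So this total cofibre is $(2d+2)$-connective. By (\ref{lang}), so is the cone of $C_*(\Bs_v)\arr C_*(\Es(F_v))$. Since $\Es(F_v)$ is simply connected, the claim follows from the Serre spectral sequence.
\end{proof}

To pass from finite to integral coefficients we use the theorem of Bux, K\"ohl and Witzel \cite{BKW} that $G(A)$ is of type $F_{dr-1}$. It implies that $H_n(\Gamma(N),\z)$ is finitely generated for $n<dr$.

\begin{thm}\label{main}
The map $H_n(G(A),\z_{(\ell)})\arr H_n(\Ts_S,\z_{(\ell)})$ is bijective for $n<dr$ and surjective for $n=dr$. Moreover, $H_n(G(F),\z_{(\ell)})\simeq\varinjlim_SH_n(\Ts_S,\z_{(\ell)})$ for all $n$.
\end{thm}
\begin{proof}
Consider the map of cubes $C_*(Y_J^\sigma)\arr C_*(|Y_J|^{h\sigma})$, and let $(Q_J)$ be the cube of its cones. By Proposition~\ref{cube}, the total cofibre of the first cube is $(d+1)r$-connective. By (\ref{TS}), the second cube is fibred over $\Es(A)$, and the total cofibre of its fibres is $\bigotimes_v\widetilde C_*(\Phi_v)[1]$. By Lemma~\ref{local} this is $(2d+2)r$-connective. Hence the total cofibre of $(Q_J)$ is $((d+1)r+1)$-connective.

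If $J$ is not spherical, then $Y_J=B\GG_J$ with $\GG_J$ connected, by Lemma~\ref{strata}(ii). So $Q_J=0$ by (\ref{lang}). Taking the total cofibre one place at a time, we find that it equals
\[
\Big(\hocolim_{J\ {\rm spherical}}Q_J\Big)[r].
\]
By Lemma~\ref{strata}(i) and (\ref{TS}), this homotopy colimit is the cone of $C_*(BG(A))\arr C_*(\Ts_S)$. So the mod $\ell$ homology of the cone vanishes in degrees $\leq dr$.

In these degrees the integral homology of the cone is finitely generated. It therefore vanishes after localization at $\ell$. The last claim follows because $G(F)$ is the union of the groups $G(A)$.
\end{proof}

\begin{thm}\label{csp}
The group $G(\OO_N)$ acts trivially on $H_n(\Gamma(N),\z[\frac1p])$ for $n<dr$.
\end{thm}
\begin{proof}
It suffices to treat a root element $g\in G(\OO_N)$. Then $g^p=1$. Let $\varepsilon$ be the idempotent $1-p^{-1}\sum_{i=0}^{p-1}g^i$. It acts on the cube of Proposition~\ref{cube} through the level structures.

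Let $J$ be non-spherical and let $\HH$ be the kernel of $\GG_J\arr G_N$. By Lemma~\ref{strata}(ii), $Y_{J,N}=B\HH$. So $Y^\sigma_{J,N}$ is the realization of a simplicial object with terms $\HH^{j+1}$. The element $g$ lifts to a root element of $\GG_J(\F_q)$, which acts on these terms by conjugation. Since $\GG_J$ is connected, this action is trivial on their homology. Thus $g$ acts unipotently on $H_*(Y^\sigma_{J,N})$. As its order is prime to $\ell$, we get $\varepsilon C_*(Y^\sigma_{J,N})=0$.

As in the previous proof, the total cofibre of $(\varepsilon C_*(Y_{J,N}^\sigma))_J$ is now $\varepsilon C_*(B\Gamma(N))[r]$. By Proposition~\ref{cube}, $\varepsilon H_n(\Gamma(N),\z/\ell)=0$ for $n<dr$ and all $\ell\neq p$. Finite generation gives $\varepsilon H_n(\Gamma(N),\z[\frac1p])=0$.
\end{proof}

\section{The homology of $\PSL_2$ and $\SL_n$}\label{sec4}

\begin{thm}\label{PSL}
Let $\ell\neq p$ be an odd prime.
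\par{\rm (i)} If $r\geq4$, then $H_3(\PSL_2(A),\z_{(\ell)})\simeq\z_\ell/(q^2-1)\oplus\bigoplus_{v\in S}\z_\ell/(q_v+1)$.
\par{\rm (ii)} Let $0<n<r$ and $\ell\nmid\prod_{v\in S}(q_v^2-1)$. Then $H_n(\PSL_2(A),\z_{(\ell)})$ is isomorphic to $H_n(K(K_2(A),2),\z_{(\ell)})$ if $n\leq2\ell-2$, and it is zero if $\ell\nmid|K_2(A)|$.
\end{thm}
\begin{proof}
Since $\ell$ is odd, we may replace $\PSL_2(A)$ by $\SL_2(A)$, and then by $\Ts_S$. In this proof homology has coefficients in $\z_{(\ell)}$.

The map $c_2:|B\SL_2|\arr K(\z_\ell(2),4)$ is bijective on $\pi_j$ for $j\leq2\ell$. Let $R$ be $A$ or $F_v$, and write $H^i(R)=H^i_{\text{\'et}}(R,\z_\ell(2))$. These rings have cohomological dimension $2$, and $H^0(R)=0$. So in degrees $\leq2\ell-2$ the space $\Es(R)$ has the homology of
\begin{equation}\label{EM}
K(H^2(R),2)\times K(H^1(R),3).
\end{equation}
In particular $H_3(\Es(R))=H^1(R)$, and $H_4(\Es(R))$ is the symmetric square of $H^2(R)$. We have
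\[
H^1(A)=\z_\ell/(q^2-1),\qquad H^1(F_v)=\z_\ell/(q_v^2-1),\qquad H^2(F_v)=\z_\ell/(q_v-1).
\]
Moreover $H^2(A)=K_2(A)\otimes\z_\ell$ by Tate's theorem \cite{Tat}. There is an exact localization sequence
\[
H^2(A)\arr\bigoplus_{v\in S}H^2(F_v)\arr\z_\ell/(q-1)\arr0,
\]
in which every summand maps onto the last group.

(i) By Lemma~\ref{local}, the Serre spectral sequences give a commutative diagram with exact rows
\[
\begin{tikzcd}[column sep=small]
H_4(\Es(A))\ar[r]\ar[d]&\bigoplus_vH_3(\Phi_v)\ar[r]\ar[d,equal]&H_3(\Ts_S)\ar[r]\ar[d]&H^1(A)\ar[r]\ar[d]&0\\
\bigoplus_vH_4(\Es(F_v))\ar[r]&\bigoplus_vH_3(\Phi_v)\ar[r]&\bigoplus_vH_3(\Bs_v)\ar[r]&\bigoplus_vH^1(F_v)\ar[r]&0.
\end{tikzcd}
\]
We claim that the left vertical map is surjective. This is clear from the localization sequence if $\ell\nmid q-1$. Otherwise, the image of $H^2(A)$ in $\bigoplus_vH^2(F_v)/\ell\simeq\F_\ell^r$ is, in suitable coordinates, the hyperplane $\sum x_v=0$. Since $r\geq3$, the functions $x_v^2$ are linearly independent on this hyperplane. This proves the claim.

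It follows that the kernel of $H_3(\Ts_S)\arr H^1(A)$ maps isomorphically to the sum of the kernels of the maps $H_3(\Bs_v)\arr H^1(F_v)$. The Mayer-Vietoris sequence of $\Bs_v$ is
\[
H_3(k_v^\times)\arr H_3(\SL_2(k_v))^{\oplus2}\arr H_3(\Bs_v)\arr0 .
\]
The copy of $H_3(\SL_2(k_v))=\z_\ell/(q_v^2-1)$ at the standard vertex maps isomorphically to $H^1(F_v)$. The map $H_3(k_v^\times)\arr H_3(\SL_2(k_v))$ is bijective if $\ell\mid q_v-1$, and its source is zero otherwise. Hence
\[
H_3(\Bs_v)\simeq H^1(F_v)\oplus\z_\ell/(q_v+1).
\]
The projections to the second summands split off the kernel of $H_3(\Ts_S)\arr H^1(A)$, and (i) follows.

(ii) The spaces $\Bs_v$ are acyclic, because $\ell$ does not divide the order of $\SL_2(k_v)$. The spaces $\Es(F_v)$ are contractible by (\ref{descent}). So $\Ts_S$ has the homology of $\Es(A)$. Since $H^1(A)=0$, the first claim follows from (\ref{EM}). If also $H^2(A)=0$, then $\z_\ell(2)$ has no cohomology over $A$, and $\Es(A)$ is contractible by (\ref{descent}).
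\end{proof}

\begin{thm}\label{stab}
Let $n\geq2$ and let $R=F$, or $R=A$ with $r\geq3$. Then
\[
H_i(\SL_{n+1}(R),\SL_n(R);\z[\tfrac1p])=0\qquad\text{for }i\leq2n-1.
\]
\end{thm}
\begin{proof}
It suffices to treat $R=A$, with coefficients in $\z_{(\ell)}$ for each $\ell\neq p$. Let $\Es_n$ be the space $\Es(A)$ for $G=\SL_n$. Here $d=n-1$, so $dr\geq2n-1$. By Theorem~\ref{main} and Lemma~\ref{local}, the relative homology of $B\SL_n(A)\arr\Es_n$ vanishes in degrees $\leq2n-1$. In the same way, that of $B\SL_{n+1}(A)\arr\Es_{n+1}$ vanishes in degrees $\leq2n+1$.

The fibre of $|B\SL_n|\arr|B\SL_{n+1}|$ is the $\ell$-completed sphere $S^{2n+1}$. Passing to maps from $|U|$, and then to homotopy fixed points, lowers the connectivity by at most $2$. So the fibre of $\Es_n\arr\Es_{n+1}$ is $(2n-2)$-connected, and the relative homology of this map vanishes in degrees $\leq2n-1$. The claim follows.
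\end{proof}

\begin{rem}
For $n=2$, Theorem~\ref{PSL}(i) and its proof show that $H_3(\SL_2(A))\arr H_3(\SL_3(A))$ is in general not injective. So the range of Theorem~\ref{stab} is sharp in this case. Some lower bound on $r$ is also needed in Theorem~\ref{PSL}(i). For $A=\F_q[t]$, the group $\SL_2(A)$ has the same $\ell$-local homology as $\SL_2(\F_q)$ \cite{Knu}, and the local summand is absent.
\end{rem}

\end{document}
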